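\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Scaling laws for critical gKdV]{Sharp criterion for the scaling law of solitary waves of the mass critical generalized KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $\partial_tu+\partial_x(\partial_x^2u+u^5)=0$, we study which functions describe the scale of a soliton as $t\to+\infty$. We prove that any global $H^1$ solution which stays $L^2$-close to the family of solitons is the sum of a soliton of scale $\lambda(t)$ and of a residue which scatters in $L^2$, and that
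\[
\int_1^\infty \frac{\lambda^3(t)}{t^2}\,dt<\infty .
\]
Conversely, every function satisfying this condition and two mild regularity assumptions is the asymptotic scale of a solution whose initial data is arbitrarily close to the ground state in $H^1$, and whose residue scatters in $H^1$. This contains the flattening rates $t^\nu$, $0<\nu<\frac13$, of Martel and Pilod. It also gives the rates $t^{1/3}(\log t)^{-p}$ exactly for $p>\frac13$, arbitrarily slow flattening, and scales oscillating between $0$ and $+\infty$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main results}
This article deals with real solutions of the mass critical generalized Korteweg-de Vries equation
\begin{equation}\label{gkdv}
\partial_tu+\partial_x(\partial_x^2u+u^5)=0,\qquad x\in\R .
\end{equation}
By Kenig, Ponce and Vega \cite{KPV}, initial data in $H^1$ generate solutions which depend continuously on the data and can be continued as long as their $H^1$ norm is bounded. These solutions conserve the mass $\int u^2$ and the energy $E(u)=\frac12\int u_x^2-\frac16\int u^6$. Let $Q(x)=(3\operatorname{sech}^2(2x))^{1/4}$, so that $Q''+Q^5=Q$, and set
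\[
Q_{\lambda,\sigma}(x)=\lambda^{-\frac12}Q\Big(\frac{x-\sigma}\lambda\Big).
\]
The solitons $Q_{\lambda,\sigma+\lambda^{-2}t}$ all have the same mass and zero energy. The conservation laws therefore do not fix the scale $\lambda(t)$ of a solution close to this family. The following is known about its behavior.
\begin{itemize}
\item For data close to $Q$ and decaying fast enough on the right, a global solution which remains close to the solitons has a convergent scale. See Martel, Merle and Rapha\"el \cite{MMR1}, and \cite{MMNR}.
\item Explicit slowly decaying tails produce blowup in infinite time, with $\lambda(t)\sim ct^{-\nu}$ for any $\nu>0$, or with an exponential rate \cite{MMR3}.
\item Martel and Pilod \cite{MP20} obtained flattening solitons, with $\lambda(t)\sim ct^\nu$ for any $\nu\in(0,\frac13)$. Their residue is small in $H^1$ and tends to $0$ in $H^1(x>\frac12\sigma(t))$.
\item Later constructions concern blowup in finite time, with power rates \cite{Man,MP24,MP26}. For the critical Zakharov-Kuznetsov equation, finite time rates with logarithmic corrections are obtained in \cite{Bo}.
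\end{itemize}
Each of these constructions matches an explicit profile with an explicit rate. Larger classes of rates, including oscillating ones, are known for some energy critical models \cite{DHKS,GNT,Pi}, but we know of no such result for \eqref{gkdv}, nor of a characterization of the possible rates.

We call a function $\ell:[1,\infty)\to(0,\infty)$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $\tau\mapsto\log\ell(e^\tau)$ is uniformly continuous on $[0,\infty)$;
\item[(A2)] there is $C>0$ such that $\ell(t')/t'\le C\,\ell(t)/t$ for $1\le t\le t'$.
\end{itemize}
This class contains the $\mathcal C^1$ functions with $-C\le t\ell'/\ell\le1$, the continuous concave functions, and the continuous regularly varying functions of index less than $1$. Let $S(t)=e^{-t\partial_x^3}$.

\begin{theorem}\label{th:1}
Let $\ell$ be admissible and such that
\begin{equation}\label{crit}
\int_1^\infty\frac{\ell^3(t)}{t^2}\,dt<\infty .
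\end{equation}
For any $\delta>0$, there exists $u_0\in H^1$ with $\|u_0-Q\|_{H^1}\le\delta$ such that the corresponding solution of \eqref{gkdv} is global for $t\ge0$ and has the form $u(t)=Q_{\lambda(t),\sigma(t)}+w(t)$, where
\[
\lambda(t)\sim\ell(t),\qquad \sigma(t)\sim\int_1^t\frac{d\tau}{\ell^2(\tau)}\qquad\text{as }t\to+\infty,
\]
and, for some $w_+\in H^1$,
\[
\sup_{t\ge0}\|w(t)\|_{H^1}\le\delta,\qquad \lim_{t\to+\infty}\|w(t)-S(t)w_+\|_{H^1}=0 .
\]
In particular, $\|w(t)\|_{H^1(x>0)}\to0$ as $t\to+\infty$.
\end{theorem}

The choice $\ell(t)=ct^\nu$ gives \cite[Theorem 1.1]{MP20}, with any constant $c>0$ and with a complete description of the residue. The next result shows that \eqref{crit} is necessary. It requires no decay of the data.

\begin{theorem}\label{th:2}
There exists $\alpha^*>0$ with the following property. Let $u$ be an $H^1$ solution of \eqref{gkdv} on $[0,\infty)$ such that
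\begin{equation}\label{tube}
\sup_{t\ge0}\|u(t)-Q_{\lambda_\sharp(t),\sigma_\sharp(t)}\|_{L^2}\le\alpha^*
\end{equation}
for some measurable functions $\lambda_\sharp>0$ and $\sigma_\sharp$. Then
\[
\int_1^\infty\frac{\lambda_\sharp^3(t)}{t^2}\,dt<\infty,\qquad \lim_{t\to+\infty}t^{-\frac13}\lambda_\sharp(t)=0 .
\]
Moreover, there exist $\mathcal C^1$ functions $\lambda\in[\frac12\lambda_\sharp,2\lambda_\sharp]$ and $\sigma$, and $w_+\in L^2$, such that
\[
\lim_{t\to+\infty}\|u(t)-Q_{\lambda(t),\sigma(t)}-S(t)w_+\|_{L^2}=0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} Let $\ell$ be admissible. There is an $H^1$ solution satisfying \eqref{tube} with $\lambda_\sharp\sim\ell$ if and only if \eqref{crit} holds.

{\rm(ii)} Let $\ell$ be any positive nondecreasing function. There is an $H^1$ solution satisfying \eqref{tube} with $\lambda_\sharp(t)\ge\ell(t)$ for large $t$ if and only if \eqref{crit} holds.
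\end{corollary}

\begin{remark}
The rate $t^{1/3}(\log t)^{-p}$ occurs if and only if $p>\frac13$. The rates $\log t$, $\log\log t$ and $1/\log t$ occur. The law $2+\sin\log t$ gives a solution bounded in $H^1$ whose scale has no limit. The law $\exp(\sqrt{\log t}\,\sin\sqrt{\log t})$ gives $\liminf\lambda=0$ and $\limsup\lambda=\infty$. The scale can also oscillate between $t^{\nu_1}$ and $t^{\nu_2}$ for any $\nu_1<\nu_2<\frac13$. This is the infinite time counterpart of a question raised for finite time blowup in \cite[\S1.3]{MP26}.
\end{remark}

\begin{remark}
We do not claim that (A1) and (A2) are optimal. For instance, the exponential blowup rate of \cite{MMR3} does not satisfy (A1). Theorem \ref{th:2} and Corollary \ref{cor}(ii) do not involve these assumptions.
\end{remark}

\subsection*{Notation}
We write $(\cdot,\cdot)$ for the $L^2$ scalar product, $a\approx b$ for $a\lesssim b\lesssim a$, and
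\[
\Lambda v=\tfrac12v+yv_y,\quad W=5Q^4,\quad \cL=-\partial_y^2+1-W,\quad \pi v=\big((v,Q),(v,\Lambda Q),(v,y\Lambda Q)\big).
\]
The space $\mathcal Y$ consists of the smooth functions each of whose derivatives is $O(\langle y\rangle^Ce^{-|y|})$ for some $C$. A universal constant $\kappa\in(0,10^{-3}]$ is fixed in Lemma \ref{le:lin}, and implicit constants may depend on it. We set
\[
\|v\|_\loc^2=\int v^2e^{-\frac{|y|}2},\qquad \|v\|_*^2=\int(v^2+v_y^2)e^{-\kappa|y|},\qquad \|v\|_{X^j}=\|e^{\kappa y}v\|_{H^j}.
\]
For a positive weight $\varpi$, integrating $(v^2\varpi^{1/2})_y$ gives, as in \cite{Me},
\begin{equation}\label{GN}
\|\varpi v^4\|_{L^\infty}\lesssim\|v\|_{L^2}^2\int\big(\varpi v_y^2+\varpi^{-1}\varpi_y^2v^2\big).
\end{equation}

\subsection{Strategy of the proof}
(i) \emph{The formal law.} As found in \cite{MMR3,MP20}, a soliton of zero energy which travels through a slowly varying tail $f$ obeys
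\[
\sigma_t=\lambda^{-2},\qquad \frac{d}{d\sigma}\lambda^{\frac12}=\frac{c_0}2f(\sigma),\qquad\text{where}\quad c_0=\frac4{\int Q}.
\]
Hence the mass of the tail is $c_0^{-2}\int\lambda\lambda_t^2\,dt$, and Hardy's inequality suggests \eqref{crit}.

\smallskip
(ii) \emph{Estimates at the level of the mass.} We apply the energy-virial functional of \cite{MMR1} only to the linearized equation, in exponentially weighted spaces as in Pego and Weinstein \cite{PW}. The smoothing effect in these spaces lets us treat all nonlinear terms as sources. Together with a monotonicity formula of Kato type \cite{Ka,MM}, this shows that the local norm of the residue is square integrable in rescaled time. Scattering follows from smoothing along the path of the soliton, in the spirit of the works \cite{Tao,KM} on the quartic equation.

\smallskip
(iii) \emph{Control of the scale.} Instead of an explicit tail, we use an infinite train of bumps with free amplitudes. Each bump has to move the scale from one prescribed value to the next, correcting the errors made on the way. The amplitudes and the unstable mode are chosen together by a fixed point argument. Since errors in the scale do not accumulate, rough estimates suffice.

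\section{Decomposition around the soliton}
\subsection{Linearized operator}
We use the following known facts. For (i), (ii) and the first half of (iii), see \cite[Lemma 3.1]{MP20}. The second half of (iii) is due to Martel and Merle \cite[Proposition 4]{MM}; see also \cite[proof of Lemma 3.4]{MMR1}.

\begin{lemma}\label{le:L}
{\rm(i)} $\cL Q'=0$ and $\cL\Lambda Q=-2Q$. The functions $Q$, $\Lambda Q$, $y\Lambda Q$ are pairwise orthogonal, and $(Q',y\Lambda Q)=\|\Lambda Q\|_{L^2}^2$.

{\rm(ii)} There is an even $R\in\mathcal Y$ with $\cL R=W$ and $(R,Q)=-\frac34\int Q$. There is a function $P$ with $P'\in\mathcal Y$, $(\cL P)'=\Lambda Q$, $P(-\infty)=\frac12\int Q$ and $P(+\infty)=0$.

{\rm(iii)} There is $\nu_0>0$ such that, for all $v\in H^1$, both $(\cL v,v)$ and
\[
\mathcal H(v)=\int\big(3v_y^2+v^2-Wv^2+yW'v^2\big)
\]
are at least $\nu_0\|v\|_{H^1}^2-\nu_0^{-1}|\pi v|^2$.
\end{lemma}

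We define an even profile $Y_0$ and an odd profile $Z$ (the latter is used in \cite{MP24,MP26}) by
\[
Y_0=1+R+c_1\Lambda Q,\qquad Z=-\tfrac{c_0}2\big(P(y)-P(-y)\big)+c_2Q',
\]
where $c_1,c_2$ are such that $(Y_0,\Lambda Q)=(Z,y\Lambda Q)=0$. Let $Y=c_0(Y_0-Z)$. Then
\[
\pi Y=(1,0,0),\quad \pi Z=0,\quad Y(+\infty)=0,\quad Y(-\infty)=2c_0,\quad Z(\pm\infty)=\pm1 .
\]
For $a,r\in\R$, set
\[
V=aY+rZ,\qquad m^0=(m_1^0,m_2^0)=\big(c_0(r-c_0a),\,2c_0c_1a\big).
\]
Since $(\cL Y_0)'=-2c_1Q'$ and $(\cL Z)'=-c_0\Lambda Q$, we have
\begin{equation}\label{eq:V}
(\cL V)'+m_1^0\Lambda Q+m_2^0Q'=0 .
\end{equation}
Multiplying by $V$ and integrating gives
\begin{equation}\label{flux}
10\int Q^3Q'V^2-m_2^0(V,Q')=\tfrac12\big(r^2-(2c_0a-r)^2\big)=2m_1^0a .
\end{equation}

\subsection{Modulation and parameter estimates}
We say that an $H^1$ solution $u$ is \emph{$\alpha$-modulated} on a time interval starting at $0$ if there are $\mathcal C^1$ functions $\lambda>0$ and $\sigma$ such that
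\[
w=u-Q_{\lambda,\sigma},\qquad \eta(t,y)=\lambda^{\frac12}w(t,\lambda y+\sigma)
\]
satisfy $\|\eta\|_{L^2}\le\alpha$ and $(\eta,\Lambda Q)=(\eta,y\Lambda Q)=0$. In what follows $\alpha$ is small, and implicit constants do not depend on it.

By the standard modulation argument (see \cite{MM,Me}), a solution which is at each time at $L^2$-distance at most $\alpha$ from some $Q_{\lambda_\sharp,\sigma_\sharp}$ is $C\alpha$-modulated, with $|\lambda/\lambda_\sharp-1|\lesssim\alpha$. The parameters $(\lambda,\sigma)$ are unique and depend continuously on $u(t)\in L^2$.

Let $s=\int_0^t\lambda^{-3}$. We regard functions of time as functions of $t$ or of $s$, and set
\[
m=\Big(\frac{\lambda_s}\lambda,\frac{\sigma_s}\lambda-1\Big),\qquad a=(\eta,Q),\qquad n=\|\eta\|_\loc,\qquad D=\|\eta\|_* .
\]
Note that $|a|\lesssim n\le\min(\alpha,D)$. With $N=(Q+\eta)^5-Q^5-W\eta$, the equation becomes
\begin{equation}\label{eq:eta}
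\eta_s=\partial_y(\cL\eta-N)+m_1\Lambda(Q+\eta)+m_2\partial_y(Q+\eta).
\end{equation}
Given a $\mathcal C^1$ function $r(s)$, which will stand for the value of the tail, we define
\[
\eps=\eta-aY-rZ,\qquad \mu=m-m^0 .
\]
Thus $\pi\eps=0$.

\begin{lemma}\label{le:mod}
It holds
\begin{gather}
|m|\lesssim n+D^2,\qquad |\mu|\lesssim\|\eps\|_\loc+D^2,\qquad |a_s|\lesssim D^2,\label{est:m}\\
|a_s-2m_1^0a|+|a_s-2m_1a|\lesssim\big(|a|+|r|+\|\eps\|_\loc\big)\|\eps\|_\loc+nD^2.\label{est:a}
\end{gather}
\end{lemma}
\begin{proof}
The Sobolev inequality and \eqref{GN} give
\begin{equation}\label{sob}
\|e^{-\kappa|y|}\eta^2\|_{L^\infty}\lesssim D^2,\qquad \|e^{-\kappa|y|}\eta^4\|_{L^\infty}\lesssim\alpha^2D^2 .
\end{equation}
Hence $\int e^{-2|y|/3}|N-10Q^3\eta^2|\lesssim nD^2$ and $\int e^{-2|y|/3}|N|\lesssim D^2$. Differentiating $(\eta,\phi)=0$ for $\phi=\Lambda Q$ and $\phi=y\Lambda Q$, we find
\[
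-(\eta,\cL\phi')+m_1(\Lambda Q,\phi)+m_2(Q',\phi)=O(|m|n+D^2).
\]
This system for $m$ is invertible and $n\le\alpha$. Thus $|m|\lesssim n+D^2$, and the right-hand side is $O(D^2)$. By \eqref{eq:V}, the left-hand side vanishes when $(\eta,m)$ is replaced by $(V,m^0)$. This gives the bound on $\mu$.

Next, \eqref{eq:eta} yields $a_s=(N,Q')-m_2(\eta,Q')$, so that $|a_s|\lesssim D^2$. Inserting $\eta=V+\eps$ and $m=m^0+\mu$ in this identity and using \eqref{flux}, we obtain \eqref{est:a}.
\end{proof}

\section{Energy estimates}
\subsection{The linearized equation}
\begin{lemma}\label{le:lin}
There is $\kappa\in(0,10^{-3}]$ such that the following holds. If $z\in\mathcal C([s_1,s_2];X^0)$ solves
\[
z_s=\partial_y\cL z+\mu_1\Lambda Q+\mu_2Q'+G
\]
for some integrable functions $\mu_1(s)$, $\mu_2(s)$, then, uniformly in $s_1,s_2$,
\[
\|z\|_{L^2_sX^0}\lesssim\|z(s_1)\|_{X^0}+\|G\|_{L^1_sX^{-1}+L^2_sX^{-2}}+\|\pi z\|_{L^2_s}.
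\]
\end{lemma}
\begin{proof}
\emph{Step 1. Reduction to a smooth source.} Let $A=-\partial_y^3+\partial_y$. The symbol of $e^{\kappa y}Ae^{-\kappa y}$ has real part $-3\kappa\xi^2-\kappa+\kappa^3$. By the Fourier transform, solutions of $v_s=Av+G$ satisfy
\begin{equation}\label{free}
\|v\|_{L^\infty_sX^j}+\|v\|_{L^2_sX^{j+1}}\lesssim\|v(s_1)\|_{X^j}+\|G\|_{L^1_sX^j+L^2_sX^{j-1}}.
\end{equation}
Let $z_1$ solve this equation with source $G$ and data $z(s_1)$. For $i=2,3$, let $z_i$ solve it with source $-\partial_y(Wz_{i-1})$ and zero data. By \eqref{free}, the norms of $z_i$ in $L^2_sX^{i-1}$, $i=1,2,3$, are bounded by the right-hand side of the desired estimate.

The function $z-z_1-z_2-z_3$ vanishes at $s_1$ and solves the equation of the lemma with source $-\partial_y(Wz_3)\in L^2_sX^1$. By \eqref{free} again, it belongs to $\mathcal C_sX^2\cap L^2_sX^3$. We subtract from it the combination of $\Lambda Q$ and $Q'$ which makes it orthogonal to $\Lambda Q$ and $y\Lambda Q$. By Lemma \ref{le:L}(i), this only changes $\mu_1,\mu_2$, and the coefficients are $O(|\pi z|+\|z_1+z_2+z_3\|_{X^0})$.

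It is thus enough to prove that
\begin{equation}\label{lin2}
\|z\|_{L^2_sX^1}\lesssim\|G\|_{L^2_sX^1}+\|(z,Q)\|_{L^2_s}
\quad\text{if}\quad z(s_1)=0,\quad (z,\Lambda Q)=(z,y\Lambda Q)=0 .
\end{equation}

\emph{Step 2. The energy-virial functional.} In this step, implicit constants are independent of $\kappa$. The orthogonality conditions give $|\mu|\lesssim\|z\|_{X^0}+\|G\|_{X^0}$, and we have $(z,Q)_s=(G,Q)$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $[-1,1]$ and $\vartheta(y)=y$ for $|y|\ge2$. Set
\[
\varphi=e^{2\kappa y},\qquad \psi=e^{2\sqrt\kappa\,\vartheta(\sqrt\kappa y)},\qquad
\mathcal F=\int\psi(z_y^2-Wz^2)+\int\varphi z^2,\qquad v=e^{\kappa y}z .
\]
Then $\psi=1$ for $|y|\le\kappa^{-1/2}$, $\psi'\ge0$, $\psi/\varphi=1+O(\sqrt\kappa)$ and $|\psi'''|\lesssim\kappa^2\varphi$. Moreover, $|\pi v|\le|(z,Q)|+C\kappa\|v\|_{L^2}$. Since $\mathcal F=(\cL v,v)+O(\sqrt\kappa)\|v\|_{H^1}^2$, Lemma \ref{le:L}(iii) shows that $\mathcal F+C(z,Q)^2\ge0$ for small $\kappa$.

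After integration by parts, the contribution of $\partial_y\cL z$ to $\mathcal F_s$ is
\begin{align*}
&-3\int\psi'z_{yy}^2-\int(3\varphi'+\psi'-\psi''')z_y^2-\int(\varphi'-\varphi''')z^2+\int\big(\varphi'W-(\varphi-\psi)W'\big)z^2\\
&+4\int\psi'Wz_y^2+\int\big(\psi'(W-W^2-2W'')-3\psi''W'-\psi'''W\big)z^2 .
\end{align*}
The second line is $O(e^{-1/\sqrt\kappa})\|v\|_{H^1}^2$. Since $\varphi'W-(\varphi-\psi)W'=2\kappa\varphi(W-yW')+O(\kappa^2)\varphi$, the first line is at most $-2\kappa\mathcal H(v)+C\kappa^2\|v\|_{H^1}^2$.

For $\phi=\Lambda Q$ or $\phi=Q'$, the contribution of $\mu_i\phi$ is
\[
2\mu_i\big[(z,\cL\phi)+2\kappa(z,y\phi)+O(\kappa^2)\|v\|_{H^1}\big].
\]
By Lemma \ref{le:L}(i) and $yQ'=\Lambda Q-\frac12Q$, the bracket is $O(|(z,Q)|+\kappa^2\|v\|_{H^1})$. The contribution of $G$ is $O(\|v\|_{H^1}\|G\|_{X^1})$. Using the coercivity of $\mathcal H$ and fixing $\kappa$ small, we obtain
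\[
\big(\mathcal F+C(z,Q)^2\big)_s+\kappa\nu_0\|z\|_{X^1}^2\le C_\kappa\big((z,Q)^2+\|G\|_{X^1}^2\big).
\]
Integrating this inequality proves \eqref{lin2}.
\end{proof}

\subsection{Control by the incoming wave}
\begin{lemma}\label{le:in}
Let $u$ be $\alpha$-modulated and $L\ge1$. With time integrals taken over $[s_1,s_2]$,
\begin{align*}
\int\|\eps\|_\loc^2\,ds\lesssim e^{4\kappa L}\Big[&\int\eta^2(s_1)e^{-\kappa|y|}dy+r^2(s_1)+\int\|\eta-r\|_{L^2(L,L+1)}^2ds\\
&+\Big(\int(D^2+|r_s|)\,ds\Big)^2\Big]+e^{-\frac L4}\int(D^2+r^2)\,ds .
\end{align*}
\end{lemma}
\begin{proof}
Let $\chi$ be the translate of a fixed smooth cut-off, with $\chi=1$ for $y\le L$ and $\chi=0$ for $y\ge L+1$. By \eqref{eq:eta} and \eqref{eq:V}, the function $z=\chi\eps$ solves the equation of Lemma \ref{le:lin} with $G=G_1+G_2+G_3$, where
\begin{gather*}
G_1=\chi\big(-\partial_yN+m_1\Lambda\eta+m_2\eta_y-a_sY-r_sZ\big),\\
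G_2=[\chi,\partial_y\cL]\eps,\qquad G_3=(\chi-1)(\mu_1\Lambda Q+\mu_2Q').
\end{gather*}
On the support of $\chi$, we have $e^{\kappa y}\lesssim e^{2\kappa L}e^{-\kappa|y|}$. This controls $z(s_1)$. By \eqref{sob}, $\|e^{-\kappa|y|}N\|_{L^2}\lesssim D^2$. By \eqref{est:m},
\[
|m|\,\|\langle y\rangle e^{-\kappa|y|}\eta\|_{L^2}\lesssim(n+D^2)\min(\alpha,D)\lesssim D^2 .
\]
Hence $\|G_1\|_{X^{-1}}\lesssim e^{2\kappa L}(D^2+|r_s|)$.

The commutator is of order two, with coefficients supported in $[L,L+1]$. On this interval, $\eps=\eta-r+O(e^{-L/2}(D+|r|))$. Thus
\[
\|G_2\|_{X^{-2}}\lesssim e^{\kappa L}\|\eta-r\|_{L^2(L,L+1)}+e^{-\frac L4}(D+|r|).
\]
Finally, $\|G_3\|_{X^0}\lesssim e^{-L/2}(D+|r|+D^2)$, $|\pi z|\lesssim e^{-L/2}(D+|r|)$, and
\[
\|\eps\|_\loc^2\le\|z\|_{X^0}^2+Ce^{-\frac L4}(D^2+r^2).
\]
We apply Lemma \ref{le:lin}, placing the terms bounded by $D^2+|r_s|$ in $L^1_s$ and the others in $L^2_s$.
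\end{proof}

\subsection{Monotonicity of the mass}
Let $u$ be $\alpha$-modulated on $[0,t_1]$. We compare $w$ with a function $f$, using a weight $\Omega(x)$, in one of the following two situations.
\begin{itemize}
\item[(a)] $f=0$ and $\Omega=1$.
\item[(b)] For some $T\ge t_1$ and $x_*\in\R$, $\Omega(x)=(1+e^{-(x-x_*)/T^{1/3}})^{-1}$, $f\in\mathcal C^1([0,t_1];H^3)$, and
\[
\lambda\le\alpha T^{\frac13},\quad \|w\|_{L^6_tL^\infty_x}\le1,\quad \|f\|_{L^2}\le\alpha,\quad |f|\le T^{-\frac16},\quad |f_x|\le T^{-\frac12}.
\]
\end{itemize}
Let $\phi(y)=(1+e^{-\gamma(y-L)})^{-1}$, where either $(\gamma,L)=(\frac\kappa2,0)$, or $\gamma=\frac14$ and $L\ge1$. With $x=\lambda y+\sigma$, set
\begin{gather*}
F=\lambda^{\frac12}f,\qquad q=\eta-F,\qquad \mathcal E=f_t+(f_{xx}+f^5)_x,\qquad \Omega_\sigma=\Omega(\sigma),\\
\cM=\int\Omega\,\phi\,q^2\,dy,\qquad \mathcal K=\int\Omega\,\phi'(q^2+q_y^2)\,dy .
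\end{gather*}

\begin{lemma}\label{le:mono}
Uniformly in $L$, $T$ and $x_*$,
\begin{align*}
\sup\cM+\int\mathcal K\,ds\lesssim{}&\cM(0)+\|\mathcal E\|_{L^1_tL^2_x}^2+e^{2\kappa L}\Big(\int\Omega_\sigma^{\frac12}D^2ds\Big)^2\\
&+e^{-\gamma L}\int\Omega_\sigma\big(n^2+\alpha D^2+\|F\|_*^2\big)ds .
\end{align*}
\end{lemma}
\begin{proof}
In case (a), the terms containing $T$ are absent. The residue satisfies
\begin{equation}\label{eq:w}
w_t+w_{xxx}+(u^5-Q_{\lambda,\sigma}^5)_x=\lambda^{-\frac72}(m_1\Lambda Q+m_2Q')(y).
\end{equation}
Hence $v=w-f$ solves
\[
v_t+\big(v_{xx}+(f+v)^5-f^5\big)_x=-\mathcal E+\lambda^{-\frac72}H,
\]
where $H=-\partial_yN_1+m_1\Lambda Q+m_2Q'$ and $N_1=(Q+\eta)^5-Q^5-\eta^5$. Let $\Phi=\Omega(x)\phi(y)$. The Kato identity reads
\begin{align*}
\cM_t={}&\int\big[-3\Phi_xv_x^2+(\Phi_t+\Phi_{xxx})v^2+\Phi_xA_1+\Phi f_xA_2-2\Phi v\mathcal E\big]dx+2\lambda^{-3}\int\Phi qH\,dy,
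\end{align*}
with $|A_1|\lesssim v^6+f^4v^2$ and $|A_2|\lesssim|f|^3v^2+|v|^5$. We have
\[
\Phi_x=\lambda^{-1}\Omega\phi'+\Omega'\phi,\qquad \Phi_t=-\lambda^{-3}\Omega\phi'\,(1+m_2+m_1y).
\]
We shall use $\phi'\le\gamma\phi$, $|\phi''|\le\gamma\phi'$, $|\phi'''|\le\gamma^2\phi'$, the same bounds for $\Omega$ with $T^{-1/3}$ in place of $\gamma$, and their consequence
\begin{equation}\label{Om}
e^{-\alpha|y|}\Omega_\sigma\le\Omega(\lambda y+\sigma)\le e^{\alpha|y|}\Omega_\sigma .
\end{equation}

\emph{Terms which do not involve the soliton.} First,
\[
\Phi_{xxx}\le(\tfrac1{16}+C\alpha)\lambda^{-3}\Omega\phi'+T^{-1}\Phi .
\]
Applying \eqref{GN} to each of the two terms in $\Phi_x$, and using $f^4\le T^{-2/3}\le\alpha^2\lambda^{-2}$, we get
\[
\int\Phi_x|A_1|\lesssim\alpha^2\Big(\int\Phi_xv_x^2+\lambda^{-3}\mathcal K\Big)+T^{-1}\cM .
\]
Moreover,
\[
\int\Phi|f_xA_2|\lesssim\big(T^{-1}+T^{-\frac12}\|w\|_{L^\infty}^3\big)\cM,\qquad \int\Phi|v\mathcal E|\le\|\mathcal E\|_{L^2}\cM^{\frac12}.
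\]

\emph{Modulation terms in $\Phi_t$.} By \eqref{est:m} and Young's inequality,
\[
\int|m_2+m_1y|\,\Omega\phi'q^2dy\le\tfrac14\mathcal K+CD^2\int\langle y\rangle^2\Omega\phi'q^2dy .
\]
By the Cauchy-Schwarz inequality and \eqref{Om}, the last integral is
\[
\lesssim\cM^{\frac12}\Big(\int\langle y\rangle^4\Omega\phi'q^2\Big)^{\frac12}\lesssim e^{\kappa L}\Omega_\sigma^{\frac12}\cM^{\frac12}.
\]

\emph{The term $H$.} We have $\Phi+|\Phi_y|\lesssim\Omega_\sigma e^{-\gamma L}e^{|y|/3}$. We write $q=\eta-F$ and integrate by parts in each monomial $Q^{5-j}\eta^j$ of $N_1$, so that no derivative falls on $\eta$. This bounds $|\int\Phi qH|$ by $C\Omega_\sigma e^{-\gamma L}$ times
\[
\int e^{\frac{|y|}3}\big(|\eta|+|F|+|F_y|\big)\big(Q^4|\eta|+Q\eta^4\big)+|m|\,\|q\|_\loc\lesssim n^2+\alpha D^2+\|F\|_*^2 .
\]
Here we used \eqref{est:m}, \eqref{sob}, $|F|+|F_y|\le1$ and $\|q\|_{L^2}\le2\alpha$.

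Altogether, for small $\alpha$,
\begin{align*}
\cM_s+\tfrac14\mathcal K\le{}&C\lambda^3\big(T^{-1}+T^{-\frac12}\|w\|_{L^\infty}^3\big)\cM+C\big(\lambda^3\|\mathcal E\|_{L^2}+e^{\kappa L}\Omega_\sigma^{\frac12}D^2\big)\cM^{\frac12}\\
&+Ce^{-\gamma L}\Omega_\sigma\big(n^2+\alpha D^2+\|F\|_*^2\big).
\end{align*}
The coefficient of $\cM$ has a bounded integral in $s$, so Gronwall's lemma concludes the proof.
\end{proof}

By \eqref{Om}, in case (a), and in case (b) whenever $\sigma\ge x_*$, we have
\begin{equation}\label{lower}
\begin{aligned}
&\mathcal K\gtrsim\|q\|_*^2,\quad \cM\gtrsim\|q\|_\loc^2&&\text{for }(\gamma,L)=(\tfrac\kappa2,0),\\
&\mathcal K\gtrsim\|q\|_{L^2(L,L+1)}^2&&\text{for }\gamma=\tfrac14 .
\end{aligned}
\end{equation}

\section{Solutions close to the family of solitons}
\subsection{Integrability of the local norm}
\begin{proposition}\label{pr:D}
If $u$ is $\alpha$-modulated on a time interval, then $\int D^2ds\lesssim\alpha$ on this interval.
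\end{proposition}
\begin{proof}
Take $r=0$. Let all time integrals be over $[0,s]$, and let $\cD=\int D^2ds$. Lemma \ref{le:mono}(a) and \eqref{lower} give
\[
\cD\lesssim\alpha^2+\cD^2+\alpha\cD+\int n^2ds,\qquad
\int\|\eta\|_{L^2(L,L+1)}^2ds\lesssim\alpha^2+e^{2\kappa L}\cD^2+e^{-\frac L4}\cD .
\]
By Lemma \ref{le:in}, it follows that
\[
\int\|\eps\|_\loc^2ds\lesssim e^{6\kappa L}(\alpha^2+\cD^2)+e^{-\frac L5}\cD .
\]
Since $m_1^0=-c_0^2a$, \eqref{est:a} gives $a_s+c_0^2a^2\le C(\|\eps\|_\loc^2+\alpha D^2)$. As $|a|\lesssim\alpha$ and $n^2\lesssim a^2+\|\eps\|_\loc^2$, we deduce
\[
\int n^2ds\lesssim\alpha+\alpha\cD+\int\|\eps\|_\loc^2ds .
\]
Therefore $\cD\lesssim\alpha+e^{6\kappa L}(\alpha^2+\cD^2)+(\alpha+e^{-L/5})\cD$. We fix $L$ large, then take $\alpha$ small, and conclude by continuity in $s$.
\end{proof}

\subsection{Scattering of the residue}
\begin{proposition}\label{pr:S}
If $u$ is $\alpha$-modulated on a time interval, then $\|w\|_{L^6_tL^\infty_x}\lesssim\alpha^{1/2}$ on this interval. If the interval is $[0,\infty)$, then $S(-t)w(t)$ converges in $L^2$ as $t\to\infty$. If in addition $\|w\|_{L^\infty_{t,x}}\le1$ and $\int\lambda^{-2}D^2ds<\infty$, it converges in $H^1$.
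\end{proposition}
\begin{proof}
We recall from \cite{KPV91,KPV} that
\begin{equation}\label{Str}
\|S(t)g\|_{L^5_xL^{10}_t}+\|S(t)g\|_{L^6_tL^\infty_x}+\|\partial_xS(t)g\|_{L^\infty_xL^2_t}\lesssim\|g\|_{L^2},
\end{equation}
and that $u,u_x\in L^5_xL^{10}_t$ on compact time intervals. The same is then true of $w,w_x$.

For $v$ continuous with values in $L^2$, let $\|v\|_\cV$ be the sum of $\|v(0)\|_{L^2}$ and of the $2$-variation of $t\mapsto S(-t)v(t)$ in $L^2$. By the embedding $V^2\subset U^5$ (see \cite[\S2]{HHK}), $S(-t)v(t)=\sum_jc_jv_j(t)$, where $\sum|c_j|\lesssim\|v\|_\cV$ and each $v_j$ is a step function whose values $g_i$ satisfy $\sum_i\|g_i\|_{L^2}^5\le1$. All the exponents in the first two norms in \eqref{Str} are at least $5$. Hence
\begin{equation}\label{transfer}
\|v\|_{L^5_xL^{10}_t}+\|v\|_{L^6_tL^\infty_x}\lesssim\|v\|_\cV .
\end{equation}

\emph{Smoothing along the soliton.} Let $\tilde g(s,y)=\lambda^{1/2}(S(t)g)(\lambda y+\sigma)$ and $\phi=(1+e^{-y/2})^{-1}$. Then
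\[
\frac d{ds}\int\phi\tilde g^2=-\int\phi'(3\tilde g_y^2+\tilde g^2)+\int\phi'''\tilde g^2-\int(m_1y+m_2)\phi'\tilde g^2 .
\]
By \eqref{est:m}, the last term is at most $\frac14\int\phi'\tilde g^2+CD^2\|g\|_{L^2}^2$. Proposition \ref{pr:D} then gives
\begin{equation}\label{curve}
\int\big(\|\tilde g\|_\loc^2+\|\tilde g_y\|_\loc^2\big)ds\lesssim\|g\|_{L^2}^2 .
\end{equation}
Suppose that $v_t+v_{xxx}=\partial_xG_0+\lambda^{-7/2}(\partial_yG_1+G_2+G_3)(s,y)$. We claim that
\begin{equation}\label{inhom}
\|v\|_\cV\lesssim\|v(0)\|_{L^2}+\|G_0\|_{L^1_xL^2_t}+\big\|e^{\frac{|y|}4}(|G_1|+|G_2|)\big\|_{L^2_{s,y}}+\|G_3\|_{L^1_sL^2_y}.
\end{equation}
Indeed, by duality, \eqref{Str} and \eqref{curve}, the increment of $S(-t)v$ over a subinterval is bounded by the last three norms taken over that subinterval. By Minkowski's inequality, the squares of these norms are superadditive with respect to the time interval. This proves \eqref{inhom}.

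\emph{Convergence in $L^2$.} We apply \eqref{inhom} to \eqref{eq:w}. We have $|(Q+\eta)^5-Q^5|\lesssim Q^4|\eta|+|\eta|^5$, so this term splits into a part $|G_1|\lesssim Q^4|\eta|$ and a part $|G_0|\lesssim|w|^5$. We also split
\begin{equation}\label{split}
m=m'+m'',\qquad |m'|\lesssim n,\qquad |m''|\lesssim D^2,
\end{equation}
which defines $G_2$ and $G_3$. Thus $\|w\|_\cV\lesssim\alpha^{1/2}+\|w\|_{L^5_xL^{10}_t}^5$ on every compact interval $[0,t_1]$. By \eqref{transfer} and continuity in $t_1$, $\|w\|_\cV\lesssim\alpha^{1/2}$. This proves the first two assertions, since a function of finite $2$-variation has a limit.

\emph{Convergence in $H^1$.} We differentiate \eqref{eq:w} in $x$ and use
\[
\big|\partial_y[(Q+\eta)^5-Q^5]\big|\lesssim Q^4(|\eta|+|\eta_y|)+\eta^4|\eta_y|+Q\eta^4 .
\]
At a point where $|\eta|>1$, we have $\lambda>1$ because $|w|\le1$. Hence $\lambda^{-1}Q\eta^4\lesssim\lambda^{-1}Q|\eta|+|\eta|^5$. So \eqref{inhom} applies to $w_x$, with $|G_0|\lesssim w^4(|w_x|+|w|)$, with $|G_1|\lesssim\lambda^{-1}Q(|\eta|+|\eta_y|)$, and with $G_2,G_3$ given by $\lambda^{-1}m'$, $\lambda^{-1}m''$. We obtain
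\[
\|w_x\|_\cV\lesssim\|w_x(0)\|_{L^2}+\alpha^2\big(\|w_x\|_{L^5_xL^{10}_t}+1\big)+\Big(\int\lambda^{-2}D^2ds\Big)^{\frac12}.
\]
By \eqref{transfer}, $\|w_x\|_\cV$ is bounded uniformly in $t_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:2}}
The solution is $C\alpha^*$-modulated on $[0,\infty)$, with $\lambda\in[\frac12\lambda_\sharp,2\lambda_\sharp]$. The scattering statement is Proposition \ref{pr:S}. With the notation \eqref{split}, let $\tilde\lambda=\lambda\exp(-\int_0^sm_1'')$. By Proposition \ref{pr:D}, $\tilde\lambda\approx\lambda$. Since $\tilde\lambda_s/\tilde\lambda=m_1'$,
\[
\int_0^\infty\big|(\tilde\lambda^{\frac32})_t\big|^2dt\approx\int|m_1'|^2ds\lesssim\int D^2ds<\infty .
\]
Hardy's inequality gives $\int_1^\infty\tilde\lambda^3t^{-2}dt<\infty$, and the Cauchy-Schwarz inequality gives $\tilde\lambda^{3/2}=o(t^{1/2})$. \qed

\section{Construction of solitons with a prescribed scale}
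Let $\ell$ be as in Theorem \ref{th:1}, and let $t_0$ be a large parameter. Constants may now depend on $\ell$, but not on $t_0$. Unless otherwise stated, $o(1)$ denotes a quantity which tends to $0$ as $t_0\to\infty$, uniformly in all indices and parameters.

\subsection{Discretization of the law}
Let
\[
b(t)=\frac{\ell^3(t)}t,\qquad I(t)=\int_t^\infty b(\tau)\frac{d\tau}\tau .
\]
By (A1), $b\lesssim I$ and $\ell\gtrsim t^{-n_0}$ for some $n_0>0$. In particular, $t^{-1/3}\ell(t)\to0$. On $[t_0,\infty)$, we replace $\ell$ by
\[
\max\big\{(t/t_0)^{-n_0-1},\ \min\{\ell(t),(t/t_0)^{\frac13}\}\big\},
\]
and keep the notation $\ell$, $b$, $I$. The new function coincides with the old one for large $t$, and satisfies (A1) and (A2) uniformly in $t_0$. Moreover, $\ell(t_0)=1$ and $I(t_0)=o(1)$.

Let $K(t)=I(t)^{-1/100}$. We define a grid by $t_{k+1}=t_k+\tau_k$, where $\tau_k=t_k/K(t_k)$. Then $t_k\to\infty$. We write $\ell_k,b_k,I_k,K_k$ for the values at $t_k$, and set
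\[
\beta_k=\frac{\ell_k^3}{\tau_k}=K_kb_k,\qquad d_k=\frac{\tau_k}{\ell_k^2}=\frac{\ell_k}{\beta_k},\qquad x_0=0,\qquad x_{k+1}=x_k+d_k .
\]
For $k<0$, we set $x_k=kd_0$. A soliton of scale $\ell_k$ crosses $[x_k,x_{k+1}]$ in time $\tau_k$, that is, in rescaled time $1/\beta_k$. From $b\lesssim I$, we get
\begin{equation}\label{basic}
\beta_k\lesssim I_k^{\frac{99}{100}},\qquad K\lesssim b^{-\frac1{100}},\qquad K_k\lesssim\beta_k^{-\frac1{99}},\qquad d_k^3=\frac{t_k}{K_k\beta_k^2}.
\end{equation}
By (A1) and $I_k-I_{k+1}\approx b_k/K_k\lesssim I_k/K_k$, the ratio of two consecutive terms of each of the sequences $t_k,\ell_k,I_k,\tau_k,\beta_k,d_k$ is $1+o(1)$. These ratios also tend to $1$ as $k\to\infty$.

\begin{lemma}\label{le:sum}
It holds
\begin{gather}
\sum_k\beta_k=o(1),\qquad \sum_k\ell_k^{-2}\beta_k^{\frac9{10}}=o(1),\label{sum1}\\
\sum_{j\ge k}\ell_j^{-2}\beta_j^{\frac65}\lesssim I_k^{\frac16}\ell_k^{-2}\beta_k,\label{sum2}\\
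t_kd_j^{-3}\lesssim\beta_k^{\frac12}\quad\text{for }j\ge k-3,\ j\ge0.\label{sum3}
\end{gather}
\end{lemma}
\begin{proof}
Since $\int_{t_k}^{t_{k+1}}dt/t\approx1/K_k$, the sums can be compared with integrals. First, $\sum\beta_k\approx\int_{t_0}^\infty K^2b\,dt/t\approx I_0^{49/50}$. Next,
\[
\ell_k^{-2}\beta_k^{\frac9{10}}=\beta_k^{\frac7{30}}K_k^{\frac23}t_k^{-\frac23}\lesssim K_k^{-1}t_k^{-\frac23},
\]
whose sum is $O(t_0^{-2/3})$.

The sum in \eqref{sum2} is comparable to
\[
\int_{t_k}^\infty K^{\frac{11}5}b^{\frac15}\frac\ell t\,\frac{dt}t\lesssim\int_{t_k}^\infty b^{\frac16}\frac\ell t\,\frac{dt}t .
\]
By (A2) and $b\lesssim I$, for $t\ge t_k$,
\[
b^{\frac16}\frac\ell t=\Big(\frac\ell t\Big)^{\frac32}t^{\frac13}=b^{\frac12}t^{-\frac23}\lesssim\min\Big\{\Big(\frac{\ell_k}{t_k}\Big)^{\frac32}t^{\frac13},\ I_k^{\frac12}t^{-\frac23}\Big\}.
\]
We split the integral at the time where the two bounds agree. It is then $\lesssim I_k^{1/6}\ell_k/t_k\le I_k^{1/6}\ell_k^{-2}\beta_k$.

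Last, (A2) gives $t_k/t_j\lesssim(b_k/b_j)^{1/2}$ for $j\ge k-3$. Thus $t_kd_j^{-3}\lesssim(K_j\beta_j)^{3/2}b_k^{1/2}\lesssim\beta_k^{1/2}$.
\end{proof}

\subsection{Initial data and bootstrap assumption}
Fix $\chi_0\in\mathcal C_c^\infty((\frac14,\frac34))$ with $\int\chi_0=1$, and let $\theta=I_0^{1/8}$. The set of parameters is
\[
\mathcal P=\{(\xi,p):\ \xi\in[-1,1],\ p\in[-1,1]^{\mathbb N}\},
\]
which is convex and compact for the product topology. For $(\xi,p)\in\mathcal P$, let
\[
f_j(x)=\frac2{c_0}\,p_j\,\frac{\ell_j^{1/2}}{d_j}\,\chi_0\Big(\frac{x-x_j}{d_j}\Big),\qquad \fin=\sum_{j\ge0}f_j,\qquad
u_0=Q+\frac{\xi\theta\beta_0}4\,\frac Q{\|Q\|_{L^2}^2}+\Pi\fin ,
\]
where $\Pi$ is the orthogonal projection on $\{Q,\Lambda Q,y\Lambda Q\}^\perp$. The $f_j$ have disjoint supports, and
\begin{equation}\label{fj}
|f_j^{(i)}|\lesssim\beta_j^{\frac12}d_j^{-\frac12-i},\qquad \|f_j\|_{H^1}^2\lesssim\beta_j+\ell_j^{-2}\beta_j^3 .
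\end{equation}
By \eqref{sum1}, $\|u_0-Q\|_{H^1}=o(1)$, and $u_0\in H^1$ depends continuously on $(\xi,p)$. Since $\fin$ vanishes for $x<1/(4\beta_0)$, the function $\Pi\fin-\fin$ is a combination of $Q,\Lambda Q,y\Lambda Q$ with coefficients $O(\beta_0^2)$. The corresponding solution $u$ satisfies
\[
\lambda(0)=1,\qquad \sigma(0)=0,\qquad a(0)=\tfrac14\xi\theta\beta_0,\qquad D(0)\lesssim\beta_0 .
\]

We fix $\alpha$ small, independently of $t_0$. For $k\ge0$, let $\rho_k$ be the continuous function on $[0,\infty)$ which is affine on each $[x_j,x_{j+1}]$, with $\rho_k(x_j)=\delta_{jk}$. Let $\bar\sigma(t)=\max_{[0,t]}\sigma$. We define
\[
\hat\ell=\sum_k\ell_k\rho_k(\bar\sigma),\qquad \hat\beta=\sum_k\beta_k\rho_k(\bar\sigma),\qquad
\cB(t)=\max_{[0,t]}\Big(\Big|\log\frac\lambda{\hat\ell}\Big|+\frac{|a|}{\theta\hat\beta}\Big).
\]
The function $\cB$ is continuous and nondecreasing, and $\cB(0)\le\frac14$. Let $[0,t^*)$ be the largest interval on which $u$ exists, is $\alpha$-modulated, and satisfies $\cB<1$. Propositions \ref{pr:D} and \ref{pr:S} apply on this interval.

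Let $J_k$ be the interval of rescaled times, before $t^*$, on which $x_k\le\bar\sigma<x_{k+1}$, with $J_k=\emptyset$ for $k<0$. We call $J_k$ \emph{complete} if $J_{k+1}\ne\emptyset$. On $J_k$, we have $\lambda\approx\ell_k$ and $|a|\lesssim\theta\beta_k$. By \eqref{est:m} and Proposition \ref{pr:D}, $\int_J|m|\,ds\lesssim|J|^{1/2}+1$ for any interval $J$. If $s_k$ is the left endpoint of $J_k$, it follows that for $s\in J_k$,
\begin{equation}\label{pos}
\sigma(s)-x_k=\int_{s_k}^s\lambda\,ds'+O\big(\ell_k(s-s_k)^{\frac12}+\ell_k\big).
\end{equation}
Hence $|J_k|\lesssim1/\beta_k$, and $x_k-C\ell_k\le\sigma\le x_{k+1}$ on $J_k$. If $J_k$ is complete, then $|J_k|\approx1/\beta_k$, and its duration in the variable $t$ is comparable to $\tau_k$.

From now on, we take
\[
r=\lambda^{\frac12}\fin(\sigma).
\]
On $J_k$, we have $|r|\lesssim\beta_k$ and $|r_s|\lesssim\beta_k^2+\beta_k|m|$.

\subsection{Estimates across one bump}
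\begin{proposition}\label{pr:step}
For $t_0$ large, for all $(\xi,p)\in\mathcal P$ and $k\ge0$,
\[
\int_{J_k}D^2ds\le\beta_k^{\frac9{10}},\qquad \int_{J_k}\|\eps\|_\loc^2ds\lesssim\beta_k^{\frac{17}{10}},\qquad \sup_{J_k}n^2\lesssim\beta_k^{\frac9{10}} .
\]
\end{proposition}
\begin{proof}
We argue by induction on $k$, and write $\beta=\beta_k$. We replace $J_k$ by any compact initial subinterval on which the first bound holds. We shall deduce the other two bounds from the first bound for indices $j\le k$, with constants independent of $k$, and then improve the first bound by a factor $\frac12$. By continuity, this proves the proposition.

\emph{Step 1. The approximate tail.} The time elapsed at the end of $J_k$ is at most $T:=Ct_k$. Let $x_*=x_{k-2}$. As in \cite{MP26}, we use a first order expansion in time:
\[
f=\sum_{j\ge\max(k-3,0)}(f_j+t\tilde f_j),\qquad \tilde f_j=-(f_j''+f_j^5)' .
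\]
By \eqref{fj}, $|\tilde f_j^{(i)}|\lesssim\beta_j^{1/2}d_j^{-7/2-i}$. By \eqref{sum3}, $Td_j^{-3}\lesssim\beta^{1/2}$ for all indices in the sum. So $f$ satisfies the bounds \eqref{fj} on $[x_j,x_{j+1}]$. Moreover, $\ell_j^3\lesssim I_0t_k$ for $j\le k$. Hence the assumptions (b) of Lemma \ref{le:mono} hold for large $t_0$.

On $[x_j,x_{j+1}]$, we have $\mathcal E=t\tilde f_j'''+((f_j+t\tilde f_j)^5-f_j^5)'=O(T\beta_j^{1/2}d_j^{-13/2})$. Thus
\begin{equation}\label{E}
\|\mathcal E\|_{L^1_tL^2_x}^2\lesssim\sum_{j\ge k-3}\beta_j(Td_j^{-3})^4\lesssim\beta^2 .
\end{equation}
By \eqref{basic}, $d_k/T^{1/3}\ge\beta^{-1/2}$. Therefore
\begin{equation}\label{forget}
\Omega\le\beta^{10}\ \text{ on }(-\infty,x_{k-3}],\qquad\text{and}\qquad \Omega_\sigma\le\beta^{10}\ \text{ on }J_j\text{ for }j\le k-4 .
\end{equation}
The function $w(0)-f(0)$ is the sum of $\sum_{j<k-3}f_j$ and of a term bounded by $C\beta_0e^{-|x|/2}$. We use \eqref{forget} and \eqref{Om} if $k\ge3$, and $\beta_0\approx\beta$ otherwise. In both cases, $\cM(0)\lesssim\beta^2$.

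On $J_j$, $j\le k$, we have $|F|+|F_y|\lesssim\beta_j$ for $|y|\le c/\beta_j$, and $|F|+|F_y|\le1$ everywhere. Hence $\|F\|_*\lesssim\beta_j$ on $J_j$. With \eqref{forget}, \eqref{sum1} and Proposition \ref{pr:D}, we get
\begin{equation}\label{past}
\int\Omega_\sigma\|F\|_*^2ds\lesssim\beta,\qquad \int\Omega_\sigma^{\frac12}D^2ds\lesssim\beta^{\frac9{10}},
\end{equation}
where the integrals run from $0$ to the end of $J_k$. Note also that $\sigma\ge x_*$ on $J:=J_{k-1}\cup J_k$, so that \eqref{lower} holds on $J$.

\emph{Step 2. Estimate of $\eps$.} Let $L=8\log(1/\beta)$. Then $e^{-L/4}=\beta^2$ and $e^{6\kappa L}\le\beta^{-1/10}$. Lemma \ref{le:mono} with $\gamma=\frac14$, together with \eqref{E} and \eqref{past}, gives
\[
\int_J\|\eta-F\|_{L^2(L,L+1)}^2ds\lesssim e^{2\kappa L}\beta^{\frac95}.
\]
For $s\in J$ and $y\in[L,L+1]$, we have $|F-r|\lesssim L\beta^2+\beta Td_k^{-3}\lesssim\beta^{3/2}$. So the same bound holds with $r$ in place of $F$. Next,
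\[
\int_J|r_s|\,ds\lesssim\beta+\beta\int_J(D+D^2)\,ds\lesssim\beta^{\frac{19}{20}} .
\]
If $k\ge1$, then $J_{k-1}$ is complete, and so it contains a time $s'$ such that $D^2(s')\lesssim\beta^{19/10}$. If $k=0$, we take $s'=0$. Lemma \ref{le:in}, applied from $s'$, yields
\[
\int_{J_k}\|\eps\|_\loc^2ds\lesssim e^{6\kappa L}\beta^{\frac95}\le\beta^{\frac{17}{10}} .
\]

\emph{Step 3. Closing the estimate of $D$.} By Step 2, the induction hypothesis and $n\lesssim|a|+|r|+\|\eps\|_\loc$, we have $\int_{J_j}n^2ds\lesssim\beta_j$ for $j\le k$. By \eqref{forget}, $\int\Omega_\sigma n^2ds\lesssim\beta$. Now Lemma \ref{le:mono} with $(\gamma,L)=(\frac\kappa2,0)$, and $\|F\|_*\lesssim\beta$ on $J_k$, give
\[
\sup_{J_k}n^2+\int_{J_k}D^2ds\le C\big(\beta+\alpha\beta^{\frac9{10}}\big)\le\tfrac12\beta^{\frac9{10}},
\]
for $\alpha$ small and $t_0$ large.
\end{proof}

We now turn to the conservation laws. The quantity $\|\eta\|_{L^2}^2+2a$ is constant, so $\|w\|_{L^2}=o(1)$. Moreover,
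\[
\lambda^2E(u_0)=\tfrac12\|\eta_y\|_{L^2}^2-a+O\big(n^2+\alpha^4\|\eta_y\|_{L^2}^2\big).
\]
Hence $\|w_x\|_{L^2}^2\lesssim|E(u_0)|+\ell_k^{-2}\beta_k^{9/10}$ on $J_k$. By \eqref{sum1},
\begin{equation}\label{H1}
\sup_{[0,t^*)}\|w\|_{H^1}=o(1),\qquad \int\lambda^{-2}D^2ds=o(1).
\end{equation}
Since $\sum\tau_k=\infty$, a bounded time interval meets finitely many $J_k$. So there are two possibilities. Either $t^*<\infty$, the solution is $\alpha$-modulated beyond $t^*$, and $\cB(t^*)=1$; or $t^*=\infty$ and all the $J_k$ are complete.

The following two quantities are the analogues of those used in \cite{MMR3,MP20}:
\[
g=\frac a{\lambda^2},\qquad h=\lambda^{\frac12}-\frac{c_0}2\int_0^\sigma\fin .
\]

\begin{lemma}\label{le:gh}
For all $k\ge0$,
\[
\sum_{j\ge k}\int_{J_j}|g_s|\,ds\lesssim I_k^{\frac16}\ell_k^{-2}\beta_k,\qquad
\int_{J_k}|h_s|\,ds\lesssim\ell_k^{\frac12}\Big(\beta_k^{-1}\sup_{J_k}|a|+\beta_k^{\frac13}\Big).
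\]
\end{lemma}
\begin{proof}
We have $g_s=\lambda^{-2}(a_s-2m_1a)$. By \eqref{est:a} and Proposition \ref{pr:step}, $\int_{J_j}|g_s|\lesssim\ell_j^{-2}\beta_j^{27/20}$. We then use \eqref{sum2}. Next,
\[
h_s=\tfrac12\lambda^{\frac12}(\mu_1-c_0^2a-c_0rm_2).
\]
By \eqref{est:m} and Proposition \ref{pr:step}, $\int_{J_k}|\mu|\lesssim\beta_k^{7/20}$ and $\int_{J_k}|rm_2|\lesssim\beta_k^{1/2}$.
\end{proof}

\subsection{Choice of the parameters}
Let $\zeta_0:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Set $\zeta=\zeta_0(\cB)$ before $t^*$, and $\zeta=0$ afterwards. We define $\Theta(\xi,p)=(\xi',p')$ by
\[
\xi'=-\frac4{\theta\beta_0}\int\zeta g_s\,ds,\qquad
p_k'=\ell_k^{-\frac12}\big(\ell_{k+1}^{\frac12}-\ell_k^{\frac12}-e_k\big),\qquad e_k=\int\zeta\rho_k(\bar\sigma)h_s\,ds .
\]
The integral $e_k$ only involves $J_{k-1}\cup J_k$. By Lemma \ref{le:gh}, $|\xi'|\lesssim I_0^{1/24}$ and $p_k'=o(1)$. So $\Theta$ maps $\mathcal P$ into itself.

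\begin{lemma}
The map $\Theta$ is continuous.
\end{lemma}
\begin{proof}
Consider a sequence of parameters converging to $(\xi,p)$. Let $t_1\le t^*(\xi,p)$ be finite. The corresponding solutions converge in $\mathcal C([0,t_1];H^1)$. By \eqref{H1}, they are eventually $\alpha$-modulated on $[0,t_1]$. By the equations for $m$ and $a_s$ in the proof of Lemma \ref{le:mod}, the functions $\bar\sigma$, $\cB$, $g_t$, $h_t$ converge uniformly on $[0,t_1]$.

If $t^*<\infty$, we take $t_1=t^*$. Then eventually $\cB(t_1)>\frac34$, and all the integrands vanish after $t_1$.

If $t^*=\infty$, then for a given $k$ we take $t_1$ such that $\bar\sigma(t_1)>x_{k+1}$. This inequality eventually holds along the sequence, so $e_k$ converges. By Lemma \ref{le:gh}, the part of $\int\zeta|g_s|$ beyond $t_1$ is $O(\ell_k^{-2}\beta_k)$, uniformly along the sequence. This tends to $0$ as $k\to\infty$, so $\xi'$ converges.
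\end{proof}

By the Schauder-Tychonoff theorem, $\Theta$ has a fixed point $(\xi,p)$. We consider the corresponding solution.

\begin{proposition}\label{pr:fix}
It holds $t^*=\infty$, and $\sup_{J_k}|\lambda/\ell_k-1|\to0$ as $k\to\infty$.
\end{proposition}
\begin{proof}
Let $s\in J_k$ be such that $\cB(s)\le\frac12$, so that $\zeta=1$ on $[0,s]$. The equation $\xi'=\xi$ means that $g(0)=-\int\zeta g_s$. Thus $g(s)=-\int_{s'\ge s}\zeta g_s$, and Lemma \ref{le:gh} gives
\begin{equation}\label{fa}
|a(s)|\lesssim I_k^{\frac16}\beta_k .
\end{equation}
Since $h(0)=1$ and $\sum_j\rho_j=1$, we have
\[
h(s)=1+\sum_{j<k}e_j+O\Big(\int_{J_{k-1}\cup J_k}|h_s|\Big).
\]
Since $\sigma(s)\in[x_{k-1},x_{k+1}]$, we also have, with $p_{-1}=0$,
\[
\frac{c_0}2\int_0^{\sigma(s)}\fin=\sum_{j<k}p_j\ell_j^{\frac12}+O\big(\ell_k^{\frac12}(|p_{k-1}|+|p_k|)\big).
\]
The equations $p_j'=p_j$ give $\sum_{j<k}(p_j\ell_j^{1/2}+e_j)=\ell_k^{1/2}-1$. Adding the last two displays, we find
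\begin{equation}\label{fl}
\Big|\Big(\frac{\lambda(s)}{\ell_k}\Big)^{\frac12}-1\Big|\lesssim|p_{k-1}|+|p_k|+\ell_k^{-\frac12}\int_{J_{k-1}\cup J_k}|h_s| .
\end{equation}
The right-hand side of \eqref{fl} is $o(1)$, and $I_k^{1/6}/\theta=o(1)$. Hence $\cB\le\frac13$ as long as $\cB\le\frac12$. By continuity, $\cB\le\frac13$ on $[0,t^*)$, and so $t^*=\infty$.

Now \eqref{fa} holds on every $J_k$. By Lemma \ref{le:gh}, $\ell_k^{-1/2}\int_{J_k}|h_s|\to0$ as $k\to\infty$. Therefore $p_k=p_k'\to0$, and \eqref{fl} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
We take $t_0$ so large that $\|u_0-Q\|_{H^1}$ and $\sup_t\|w\|_{H^1}$ are at most $\min(\delta,1)$. By \eqref{pos} and Proposition \ref{pr:fix}, as $k\to\infty$,
\[
\int_{J_k}\lambda\,ds\sim d_k,\qquad \int_{J_k}\lambda^3ds\sim\ell_k^2d_k=\tau_k .
\]
Both series diverge, and $\tau_k/t_k\to0$, $d_k/x_k\to0$. Thus, for $s(t)\in J_k$ and $k\to\infty$,
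\[
t\sim t_k,\qquad \sigma(t)\sim x_k\sim\int_0^t\lambda^{-2}(\tau)\,d\tau .
\]
By (A1), $\lambda(t)\sim\ell(t_k)\sim\ell(t)$. The asymptotics of $\sigma$ follows.

By \eqref{H1} and Proposition \ref{pr:S}, $S(-t)w(t)$ converges in $H^1$ to some $w_+$. Finally, $\|S(t)w_+\|_{H^1(x>0)}\to0$ as $t\to+\infty$. Indeed, by density we may assume that $\widehat{w_+}\in\mathcal C_c^\infty(\R\setminus\{0\})$. For $x>0$, the derivative of the phase $x\xi+t\xi^3$ is then at least $x+ct$, and we integrate by parts. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (i), and the necessity of \eqref{crit} in (ii), follow from Theorems \ref{th:1} and \ref{th:2}. Let $\ell$ be nondecreasing and satisfy \eqref{crit}. Set
\[
\bar b(t)=\int_1^\infty\frac{\ell^3(\tau)}{\tau^2}\min\Big(\frac t\tau,\frac\tau t\Big)^{\frac12}d\tau .
\]
Then $\int_1^\infty\bar b\,dt/t<\infty$, and $\log\bar b$ is $\frac12$-Lipschitz as a function of $\log t$. Restricting the integral to $[t,2t]$ shows that $\bar b\gtrsim\ell^3/t$. For $C$ large, the function $C(t\bar b)^{1/3}$ is thus admissible, satisfies \eqref{crit}, and is larger than $2\ell$. We apply Theorem \ref{th:1} to it. \qed

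\end{document}
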